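# Magnetization of weakly disordered XY spin chains: the crossover from clean to infinite-randomness criticality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the spontaneous magnetization $m$ of a weakly random XY chain in a transverse field throughout the critical regions of its Ising and anisotropy transitions. Let $D$ measure the variance of the disorder and $\delta$ the distance from the exact critical point. We prove that $\mathbb E\,m^q\asymp\delta^{\beta}(\delta+D)^{q\beta_0-\beta}$ for every $q>0$, with constants independent of both $\delta$ and $D$. Here $\beta=(3-\sqrt5)/2$ is Fisher's exponent and $\beta_0=1/8$ or $1/4$ is the clean one. We also construct the continuum limit of the order parameter. At fixed $D/\delta$, the ratio of $m$ to its clean value converges in law and in all moments to an explicit relative determinant built from Brownian motion. The proofs start from an exact formula for $m$ in terms of the Weyl matrices of the two half chains.

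## I. Introduction

Quenched disorder, however weak, takes over close enough to the quantum critical point of an Ising or XY chain. For the random transverse-field Ising chain, Fisher [1] found by real-space decimation that the mean magnetization vanishes with exponent $\beta=(3-\sqrt5)/2$, in place of the clean value $1/8$. Decimation is controlled only when the couplings are broadly distributed. It therefore does not describe how a weakly random chain passes from one law to the other.

Bunder and McKenzie [2] studied weak disorder in the XY chain through a Dirac equation with a random mass. From its density of states and localization length they placed the Ising transition in Fisher's class. They reached the same conclusion for the anisotropy transition when only the anisotropy is random, and argued that other disorder removes this transition in a nonzero field. The order parameter is nonlocal in the fermions, and they left spin correlations and distribution functions as an open problem.

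Several parts of the picture have since been filled in. The fermionic phase boundary was related to the Anderson localization length [3]. The weak-disorder limit of the transfer matrices behind the free energy was made rigorous [4]. The magnetization of a layered Ising model was expressed as a minor of a polar factor [5]. Numerical work supports Fisher's exponent in the XY chain, and has raised the question of how it combines with the clean exponent near the isotropic line [6]. For the random XX chain, a crossover scaling form has been proposed and tested numerically [7].

Here we treat the magnetization itself, for every ratio of disorder strength to distance from criticality. The value of $\beta$ is Fisher's, and the form of our moment law is what a crossover scaling hypothesis would suggest. To our knowledge, neither a proof of this uniform law nor a continuum limit of the order parameter has been given before, even for the Ising chain.

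Section II defines the model and states the results. Section III gives an exact formula for the magnetization and separates its clean and disordered factors. Section IV takes the continuum limit, with errors controlled at all distances. Section V solves the resulting survival problem, and Section VI completes the proofs.

## II. The model

The Hamiltonian is

$$H=-\sum_n\big(J^x_n\sigma^x_n\sigma^x_{n+1}+J^y_n\sigma^y_n\sigma^y_{n+1}+h_n\sigma^z_n\big),$$

$$J^x_n=J^xe^{s+\varepsilon\xi^x_n},\qquad J^y_n=J^ye^{-s+\varepsilon\xi^y_n},\qquad h_n=he^{\varepsilon\xi^h_n}.$$

The vectors $\xi_n\in\mathbb R^3$ are independent, identically distributed, bounded and centred. Their components may be correlated. The point $(J^x,J^y,h)$ lies on one of the two clean critical lines, and $s$ tunes the chain across that line.

*Case I (Ising transition).* Here $J^x>J^y\ge0$ and $h=J^x+J^y$. Put $\beta_0=1/8$ and

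$$D=\varepsilon^2\,\mathbb E\chi^2,\qquad \chi=\frac{h\xi^h-J^x\xi^x-J^y\xi^y}{J^x-J^y}.$$

*Case A (anisotropy transition).* Here $J^x=J^y=1$ and $h=2\cos k_0$, with $0<k_0<\pi/2$. Put $\beta_0=1/4$, $\xi^\pm=(\xi^x\pm\xi^y)/2$, and

$$D_b=\tfrac12\varepsilon^2\,\mathbb E\big[(\xi^+)^2+(\xi^h-\xi^+)^2\cot^2k_0\big],\qquad D=D_b+\varepsilon^2\,\mathbb E(\xi^-)^2,\qquad\rho=D_b/D.$$

We assume $D>0$. Positive constants $c,C$ may depend on the critical point, the law of $\xi$ and the order of a moment. They never depend on $\varepsilon$, $s$ or the length of the chain. We write $X\asymp X'$ for $cX'\le X\le CX'$, and $\|\cdot\|_p$ for the $L^p$ norm over the disorder.

Take the sites $-L,\dots,L$ and delete the terms that do not commute with $\sigma^x_{\pm L}$. Let $m_L=\langle\sigma^x_0\rangle$ in the ground state with $\sigma^x_{\pm L}=1$.

### A. Fermion representation

We use the Jordan–Wigner transformation [8], with $\gamma_n=\sigma^x_n\prod_{j<n}\sigma^z_j$ and $\gamma'_n=\sigma^y_n\prod_{j<n}\sigma^z_j$. Then $H=i\sum\gamma'_nM_{nj}\gamma_{j+1}$, where $-L\le n,j<L$ and

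$$(M\psi)_n=J^x_n\psi_n-h_n\psi_{n-1}+J^y_{n-1}\psi_{n-2}.$$

The matrix $M$ is lower triangular. In the ground state, $\langle-i\gamma'_n\gamma_{j+1}\rangle=O_{nj}$ with $O=M(M^TM)^{-1/2}$. Label the indices $n<0$ by $-$ and the others by $+$. Wick's theorem gives $\langle\sigma^x_{-L}\sigma^x_L\rangle=\det O=1$ and

$$m_L=\det O_{--}.\tag{1}$$

The vector $y_n=(\psi_{n-1},J^y_{n-1}\psi_{n-2})^T$ obeys

$$y_{n+1}=A_ny_n+e_1\frac{(M\psi)_n}{J^x_n},\qquad A_n=\begin{pmatrix}h_n/J^x_n&-1/J^x_n\\J^y_n&0\end{pmatrix}.\tag{2}$$

Write $\Pi_{k,j}=A_{k-1}\cdots A_j$. The parameter $s$ enters $A_n$ only through an overall factor $e^{-s}$. Let $\lambda$ be the top Lyapunov exponent at $s=0$, and define

$$\delta=s-\lambda .$$

Let $A^0$ be the value of $A_n$ at $\varepsilon=s=0$. Its powers are bounded. We measure two-component vectors in a basis where $A^0$ is diagonal (case I) or a rotation (case A).

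### B. The disorder-free chain

Let $m^0_L(s)$ denote $m_L$ at $\varepsilon=0$, with $0<s\le1$. By (2), $\|M^{-1}\|\le C/s$, so the entries of $O$ decay exponentially, uniformly in $L$. Hence $(m_L^0)^2=\det(1-O_{+-}^TO_{+-})$ converges to the Szegő constant in Widom's form [9]. This gives the Barouch–McCoy value [10],

$$m_0(s)^8=(1-z_1^2)(1-z_2^2)(1-z_1z_2)^2,\qquad m_0(s)\asymp s^{\beta_0},\tag{3}$$

where $z_1,z_2$ are the eigenvalues of $e^{-s}A^0$.

### C. Results

**Theorem 1.** There are $\varepsilon_0,\delta_0>0$ such that the following holds for $0<\varepsilon\le\varepsilon_0$ and $|\delta|\le\delta_0$. Almost surely, $m=\lim m_L$ exists, vanishes if $\delta\le0$, and is positive if $\delta>0$. For $\delta>0$ and every $q>0$,

$$\mathbb E\,m^q\asymp\delta^{\beta}\,(\delta+D)^{q\beta_0-\beta},\qquad\beta=\frac{3-\sqrt5}{2}.\tag{4}$$

**Theorem 2.** Let $\varepsilon\to0$ and $\delta\to0^+$ with $D/\delta\to x\in[0,\infty)$. Then $m/m_0(\delta)$ converges in law, and in all positive moments, to the positive random variable $\mathcal R_x$ of Eq. (28). The law of $\mathcal R_x$ depends only on $x$ in case I, and only on $(x,\rho)$ in case A.

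## III. An exact formula for the magnetization

All statements in this section concern a fixed sample.

### A. Weyl matrices

Cutting the chain at the origin gives

$$M=\begin{pmatrix}M_-&0\\K&M_+\end{pmatrix},\qquad K=K_+K_-^T.$$

Here $K_-^T\psi=y_0$, and $K_+y$ has the entries $y^{(2)}-h_0y^{(1)}$ and $J^y_0y^{(1)}$ in rows 0 and 1. For $\omega>0$ define

$$W_-=\omega K_-^T(M_-^TM_-+\omega^2)^{-1}K_-,\qquad W_+=\omega K_+^T(M_+M_+^T+\omega^2)^{-1}K_+,$$

and put $g(\omega)=\operatorname{tr}W_-W_+$. Each of these $2\times2$ matrices depends on one half of the chain. It has the form

$$W_\pm(\omega)=\int\frac{\omega\,d\mu_\pm(E)}{E^2+\omega^2}\tag{5}$$

for a positive matrix measure $\mu_\pm$. Thus $\omega W_\pm$ increases with $\omega$, and $\mu_\pm[0,E]\le2EW_\pm(E)$.

Two further expressions will be useful:

$$\omega\,y^TW_+y=\min_\psi\big(|K_+y+M_+\psi|^2+\omega^2|\psi|^2\big),\tag{6}$$

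$$W_+=\omega\,\Phi^T(1+\omega^2GG^T)^{-1}\Phi.\tag{7}$$

Here $G=M_+^{-1}$ and $\Phi=-GK_+$. By (2), $(\Phi y)_n=e_1^T\Pi_{n+1,0}y$ and $G_{nj}=e_1^T\Pi_{n+1,j+1}e_1/J^x_j$ for $n\ge j$. The same formulas hold for $W_-$, with transposed products running to the left. By (6), $W_\pm$ and $g$ increase with $L$, so they have limits as $L\to\infty$.

Finally, let $\phi$ and $\psi$ be supported on the right and left halves. The Cauchy–Schwarz inequality gives

$$g(\omega)\ge\frac{\omega^2\langle\phi,K\psi\rangle^2}{(|M_+^T\phi|^2+\omega^2|\phi|^2)(|M_-\psi|^2+\omega^2|\psi|^2)}.\tag{8}$$

### B. The determinant

Let $S=(M_-^TM_-)^{1/2}$ and $f_\omega=\sqrt{2/\pi}\,\omega S^{1/2}(S^2+\omega^2)^{-1}K_-$. For any $2\times2$ matrix function $V(\omega)\ge0$, put

$$N=V(1+W_-V)^{-1},\qquad\mathcal K[V]=\int_0^\infty f_\omega N(\omega)f_\omega^T\,\frac{d\omega}{\omega}.$$

Both increase with $V$. The overlaps of the $f_\omega$ are

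$$\Lambda(\omega,\omega')=f_\omega^Tf_{\omega'}=\frac2\pi\int\frac{\omega\omega'E\,d\mu_-(E)}{(E^2+\omega^2)(E^2+\omega'^2)},\qquad\Lambda(\omega,\omega)\le\frac{W_-(\omega)}{\pi}.\tag{9}$$

**Lemma 1.** For every $\omega>0$,

$$m_L=\det(1-\mathcal K[W_+]),\qquad m_L^2\le 8/g(\omega).\tag{10}$$

*Proof.* Triangularity gives $O_{--}=M_-X$, where $X$ is the $(-,-)$ block of $(M^TM)^{-1/2}$. For bidiagonal matrices this step appears in Ref. [5]. Write the inverse square root as $\frac2\pi\int_0^\infty(M^TM+\omega^2)^{-1}d\omega$ and take the Schur complement:

$$X=\frac2\pi\int_0^\infty\big(S^2+\omega^2+\omega K_-W_+K_-^T\big)^{-1}d\omega.$$

The resolvent identity turns this into $S^{1/2}XS^{1/2}=1-\mathcal K[W_+]$. Since $\det M_-=\det S$, the first formula follows.

Next, $MO^T$ is symmetric. Its $(-,-)$ and $(+,-)$ blocks give

$$K=O_{+-}O_{--}^{-1}M_--M_+O_{-+}^TO_{--}^{-T}.$$

It follows that $\omega(M_+M_+^T+\omega^2)^{-1/2}K(S^2+\omega^2)^{-1/2}$ has norm at most $2\|O_{--}^{-1}\|\le2/m_L$. Its rank is at most two, and its squared Hilbert–Schmidt norm is $g$. ∎

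The proof applies to $|\det O_{--}|$ for any matrix of this block form with invertible $M_\pm$. Because $|\det O_{--}|=|\det O_{++}|$, there is also a *mirror formula* in which the two halves are exchanged.

If the eigenvalues of $W_-V$ are at most $Q$, those of $W_-N$ are at most $Q/(1+Q)$. Therefore

$$0\le f_\omega Nf_\omega^T\le\frac{Q}{1+Q}\,\frac2\pi\,\frac{\omega S}{S^2+\omega^2}.\tag{11}$$

If this holds for all $\omega$, then $\mathcal K[V]\le Q/(1+Q)$.

Suppose now that $\|W_-\|(\|V\|+\|V'\|)\le Q$ for all $\omega$. We have

$$N-N'=(1+VW_-)^{-1}(V-V')(1+W_-V')^{-1},$$

and each inverse has norm at most $1+Q$. The trace norm of $\mathcal K[V]-\mathcal K[V']$ is thus at most $(1+Q)^2$ times the integral below, and

$$\Big|\ln\frac{\det(1-\mathcal K[V])}{\det(1-\mathcal K[V'])}\Big|\le(1+Q)^3\int_0^\infty\|V-V'\|\operatorname{tr}\Lambda(\omega,\omega)\frac{d\omega}\omega.\tag{12}$$

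### C. Separation of scales

Put $\eta=\varepsilon^2+|s|$. For $u\le1$, call a sample *$u$-regular* if $u\ge\eta$ and

$$\|\Pi_{k,j}-(A^0)^{k-j}\|\le C_1(un)^{1/3}\quad\text{whenever }-n\le j\le k\le n\le1/u.$$

Fix $C_1$ so large that every sample is 1-regular and the clean chain with $s=u$ is $u$-regular.

**Lemma 2.** Let $W^c_\pm$ belong to the chain with $\varepsilon=s=0$. If a sample is $u$-regular and $L\ge1/u$, then for $\omega\ge u$,

$$\|W_\pm\|\le C,\qquad\|W_\pm-W^c_\pm\|\le C(u/\omega)^{1/6}.\tag{13}$$

For $\omega\le u$ we have $\|W_\pm\|\le Cu/\omega$.

*Proof.* For $\omega\ge1$, the resolvent identity bounds the difference by $C\sqrt\eta/\omega$. Let $\omega\le1$, and write $W^{(n)}$ for the Weyl matrix of a half chain of length $n\le1/u$.

The measures for the lengths $n$ and $L$ have the same moments in $E^2$ up to order $n-2$. Multiply the integrand of (5) by a Chebyshev polynomial in $E^2$ of degree $\lfloor n/2\rfloor$, scaled to the spectrum and equal to 1 at $E^2=-\omega^2$. This changes the integrand by a polynomial, and the multiplier is at most $Ce^{-c\omega n}$ on the spectrum. Hence

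$$\|W-W^{(n)}\|\le Ce^{-c\omega n}\big(\|W\|+\|W^{(n)}\|\big).\tag{14}$$

By (7) and regularity,

$$\|W^{(n)}\|\le C\omega n,\qquad\|W^{(n)}-W^{c,(n)}\|\le C(1+\omega n)^2(un)^{1/3}.$$

Taking $\omega n$ to be a large constant shows that $\|W\|\le C$ for $\omega\ge Cu$. Monotonicity of $\omega W$ then gives the stated bounds on $\|W\|$ at lower frequencies. The bound on the difference is trivial when $\omega/u$ is bounded. Otherwise it follows by taking $\omega n\simeq(\omega/u)^{1/14}$. ∎

**Proposition 3.** For a $u$-regular sample, let $g$ be taken at $L=\infty$ and put $g_*=\sup_\omega g$. Then

$$\limsup_L m_L\le Cu^{\beta_0}(1+g_*)^{-1/2},\tag{15}$$

$$\liminf_L m_L\ge cu^{\beta_0}\exp\Big[-(1+g_*)\int_0^ug\,\frac{d\omega}\omega\Big].\tag{16}$$

*Proof.* We work at finite $L\ge1/u$. Split $\mathcal K[W_+]=\mathcal K_<+\mathcal K_>$ at $\omega=u$.

*High frequencies.* Let $W^u_\pm$ belong to the clean chain with $s=u$. Its measures vanish below $E=cu$. For $\omega\le u$ it therefore has $\|W^u_\pm\|\le C\omega/u$ and $\operatorname{tr}\Lambda(\omega,\omega)\le C\omega^2/u^2$.

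Apply (12) with $V=W_+1_{\omega>u}$ and $V'=W_+^u$. By Lemma 2, $Q\le C$ and the integral over $\omega>u$ is bounded. The remainder is at most

$$\frac Cu\int_0^u\operatorname{tr}\Lambda(\omega,\omega)\,d\omega\le\frac Cu\int\min(1,u^3/E^3)\operatorname{tr}d\mu_-\le C\operatorname{tr}W_-(u)\le C.$$

The right half is now clean. Use the mirror formula, and (12) again, to replace $W_-$ by $W^u_-$. The low frequencies contribute $C\int_0^u(u/\omega)(\omega/u)^2d\omega/\omega\le C$. Thus

$$\det(1-\mathcal K_>)\asymp m^0_L(u).$$

*Lower bound.* By (11), $1-\mathcal K[W_+]\ge(1+g_*)^{-1}$. By (9), $\operatorname{tr}\mathcal K_<\le\int_0^ug\,d\omega/\omega$. Restoring $\mathcal K_<$ therefore costs at most the exponential in (16).

*Upper bound.* Since $(1-\mathcal K_>)^{-1}\ge1$,

$$m_L\le\det(1-\mathcal K_>)\det(1-\mathcal K_<).$$

Let $W^\sharp$ be given by (5) with $\mu_+$ restricted to $[0,u]$. Then $\|W^\sharp\|\le Cu/\omega$ and $0\le W_+-W^\sharp\le C\omega/u$. Consequently $\operatorname{tr}W_-W^\sharp\ge g-C$ for $\omega\le u$, while $g\le C$ for $\omega\ge u$. The function $W^\sharp$ arises by applying a spectral projection to $K_+$, so Lemma 1 gives

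$$\det(1-\mathcal K[W^\sharp])\le C(1+g_*)^{-1/2}.$$

Split $\mathcal K[W^\sharp]=\mathcal K^\sharp_<+\mathcal K^\sharp_>$ at $u$, and put $\Theta=\frac2\pi\arctan(S/u)\ge cS/(S+u)$. By (11), $1-\mathcal K^\sharp_<\ge\Theta$ and $\mathcal K^\sharp_>\le(1-c)\Theta$. Also $f_\omega^T\Theta^{-1}f_\omega\le CW_-(\omega)$ for $\omega\ge u$, so

$$\operatorname{tr}\Theta^{-1}\mathcal K^\sharp_>\le C\int_u^\infty\frac u\omega\frac{d\omega}\omega\le C.$$

Removing $\mathcal K^\sharp_>$ thus changes the determinant by a bounded factor. Since $\mathcal K_<\ge\mathcal K^\sharp_<$, we obtain $\det(1-\mathcal K_<)\le C(1+g_*)^{-1/2}$.

Finally let $L\to\infty$, using (3) and the monotone convergence of $g$. ∎

## IV. The continuum limit

### A. Short distances

The matrix $A_n-A^0$ is a centred term of order $\varepsilon$ plus a term of order $\eta$. Apply the Burkholder and Gronwall inequalities to

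$$\Pi_{k,j}-(A^0)^{k-j}=\sum_{j\le i<k}(A^0)^{k-i-1}(A_i-A^0)\Pi_{i,j}.$$

The left side then has $L^p$ norm at most $C_p\sqrt{\eta(k-j)}$ when $k-j\le C/\eta$.

For each dyadic length, take the largest such deviation over the dyadic intervals of that length in $[-n,n]$. Let $\mathcal N$ be the sum of these maxima. For $p>2$ and $n\le C/\eta$,

$$\|\mathcal N\|_p\le C_p\sum_{2^l\le2n}(n/2^l)^{1/p}\sqrt{\eta2^l}\le C_p\sqrt{\eta n}.$$

Every interval is a union of dyadic ones, with at most two of each length. Expanding the product bounds every deviation inside $[-n,n]$ by $C(e^{C\mathcal N}-1)$. A union bound over dyadic $n$ gives, for all $p$,

$$\mathbb P(\text{not }u\text{-regular})\le C_p(\eta/u)^p.\tag{17}$$

### B. Ising transition

The eigenvalues of $A^0$ are 1 and $J^y/J^x<1$. In its eigenbasis, the slope $w$ of a vector evolves by

$$w\mapsto\frac{A_n^{21}+A_n^{22}w}{A_n^{11}+A_n^{12}w}.$$

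For small $\varepsilon$ this is a uniform contraction of an interval $|w|\le C\varepsilon$. It has a stationary orbit $w_n$ with exponentially short memory. Put $X_n=\ln(A_n^{11}+A_n^{12}w_n)$. The transposed matrices contract slopes in the same way, and the determinant fixes the remaining entry. We obtain

$$\Pi_{k,j}=\exp\Big(\sum_{j\le n<k}X_n\Big)\Big[\operatorname{diag}\big(1,O(e^{-c(k-j)})\big)+O(\varepsilon)\Big].\tag{18}$$

Thus $\mathbb EX_n=-\delta$. First-order perturbation of the root $z=1$ of $J^xz^2-hz+J^y$ gives $X_n=-s+\varepsilon\chi_n+O(\varepsilon^2)$, so $\lambda=O(D)$. The sum of $n$ remainders has variance $O(\varepsilon^4n)$.

Let the unit of length $\ell$ tend to infinity with $D\ell\to x$ and $\delta\ell\to\bar\delta$. By Donsker's theorem, the exponential in (18), taken over $[0,t\ell)$, converges to

$$U(t)=\exp\big(-\bar\delta t+\sqrt x\,w_0(t)\big).\tag{19}$$

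From here on $w_0,w_1,w_2$ denote independent standard Brownian motions.

### C. Anisotropy transition

Write $A_n=e^{-s-\varepsilon\xi_n^-}\hat A_n$. Then $\det\hat A_n=1$ and

$$\hat A_n=\big(1+\varepsilon P_n+O(\varepsilon^2)\big)A^0,\qquad P=\begin{pmatrix}-\xi^+&2\xi^h\cos k_0\\0&\xi^+\end{pmatrix}.$$

In the basis where $A^0$ is a rotation, the generator of rotations is $\mathbb J=(A^0-\cos k_0)/\sin k_0$. The symmetric part of $P$ in that basis has squared eigenvalues

$$-\det P+\tfrac14(\operatorname{tr}P\mathbb J)^2=(\xi^+)^2+(\xi^h-\xi^+)^2\cot^2k_0.$$

Pass to the rotating frame $(A^0)^{-n}\Pi_{n,0}$, where this symmetric part turns by $2k_0$ per site. Since $e^{4ik_0}\ne1$, its covariance averages to $D_b$ per component. Since $e^{2ik_0}\ne1$, its covariances with the scalar and antisymmetric parts average to zero. The second-order term of the logarithm averages to a multiple of $\mathbb J$.

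Now let $D\ell\to x$ and $s\ell\to\bar s$. The diffusion approximation for Markov chains [11], used for the Anderson model in Ref. [12], gives convergence in law on bounded intervals to

$$U(t)=e^{-\bar st+\sqrt{(1-\rho)x}\,w_0(t)}\hat U(t),\qquad d\hat U=\sqrt{\rho x}\,(\sigma^x\circ dw_1+\sigma^z\circ dw_2)\,\hat U,\tag{20}$$

with $\hat U(0)=1$ and Stratonovich differentials. We have removed a rotation acting from the left, which does not affect $U^TU$. By Itô's formula, for every unit vector $v$, the process $\ln|\hat Uv|$ is a Brownian motion whose drift and variance both equal $\rho x$.

In both cases the left half chain gives an independent copy of $U$.

### D. Long distances

The regime $\delta\ll D$ requires estimates far beyond the length $1/D$. Take blocks of $\ell=\lceil1/D\rceil$ sites, and let $|s|\le CD$. Define

$$F(i,k)=\ln\|\Pi_{k\ell,i\ell}\|,\qquad\Delta(i,j,k)=F(i,j)+F(j,k)-F(i,k)\ge0.$$

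Let $\Omega_i$ be the largest value of $\ln\|\Pi\|$ over subintervals of block $i$. We claim that, uniformly in the indices and in small $\varepsilon$,

$$\|F(0,1)\|_p+\|\Omega_i\|_p+\|\Delta(i,j,k)\|_p\le C_p.\tag{21}$$

The first two terms are covered by Sections IV A–C. The third is bounded in case I by (18), and it vanishes in case A when $\rho=0$.

For $\rho>0$ we use a contraction argument of Le Page's type [13]. Let $\mathcal A_n$ be the block products of the $\hat A$, and put $v_n=\mathcal A_n\cdots\mathcal A_1v$. By (20) and uniform integrability, $\mathbb E|\mathcal A_1v|^{-1}\to e^{-\rho/2}$, uniformly over unit vectors. Hence $\mathbb E|v_n|^{-1}\le e^{-cn}$.

Put $r_n=\|\mathcal A_n\cdots\mathcal A_1\|/|v_n|$. Since areas are preserved, the image of any unit vector has a component perpendicular to $v_n$ of size at most $1/|v_n|$. Therefore

$$r_{n+1}\le r_n+\|\mathcal A_{n+1}\|^2/|v_n|^2,\qquad\mathbb E\sup_nr_n^{1/2}\le C.$$

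Take $v$ along the most expanded image direction of $\Pi_{j\ell,i\ell}$, which is independent of the later blocks. Then $\Delta\le\ln\sup r_n$, and (21) follows.

Let $\tilde F_n=F(0,n)-\mathbb EF(0,n)$. Equation (21) has three consequences:

$$|\mathbb EF(0,n)+\delta\ell n|\le C,\qquad\|\tilde F_n\|_p\le C_p\sqrt n,\qquad\big|\|\tilde F_{2^i}\|_2-\sigma2^{i/2}\big|\le C.\tag{22}$$

The first holds because the means are additive up to a constant. For the second, merge the blocks in pairs repeatedly. The defects $\Delta$ at each level are independent, so level $l$ contributes $O(\sqrt{n/2^l})$. The third, which defines $\sigma$, follows from $\big|\|\tilde F_{2n}\|_2-\sqrt2\|\tilde F_n\|_2\big|\le C$.

At fixed $n$, $F(0,n)$ is within $O(1)$ in $L^p$ of $\sum X_j$ in case I, and of $\ln|\Pi_{n\ell,0}v|$ in case A. These have Gaussian limits of variance $n$. Letting $\varepsilon\to0$ and then $n\to\infty$ in (22) shows that $\sigma\to1$. In case A, comparing the means gives

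$$\lambda=D_b+o(D).$$

In particular, $\eta\asymp\delta+D$ in both cases when $\delta\ge0$.

For the rest of this section let $0\le\delta\le D$. We now couple the chain to Brownian motion. Divide each half line into intervals, the $i$th containing the largest power of two not exceeding $i^2$ blocks. The centred values of $-F$ on these intervals are independent. Embed them successively in a Brownian motion of variance $\sigma^2$ by Skorokhod's construction [14], and add the drift $\delta\ell$. Call the two resulting independent processes $B_\pm$.

The couplings in each interval are sampled from their conditional law given $F$. Let $\mathcal F_t$ be generated by both Brownian motions up to time $t$ and by the auxiliary randomness. The couplings of an interval are then known at its embedding time.

Covering $T$ blocks takes $O(T^{1/3})$ intervals. By (21) and (22), the errors have the following sizes in every $L^p$:

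- The accumulated defects and errors in the means are $O(T^{1/3})$.
- The fluctuations inside an interval are $O(T^{1/3})$.
- The embedding times differ from the interval endpoints by $O(T^{5/6})$.

Since $5/12<0.43$, the Brownian modulus of continuity gives

$$|B_+(t)+F(0,i)|,\ |B_-(t)+F(-i,0)|\le T^{0.43}\qquad(0\le t,i\le T,\ |t-i|\le1),\tag{23}$$

except with probability at most $C_pT^{-p}$.

### E. Low frequencies

Let $t_\pm(\Gamma)$ be the first time at which the range of $B_\pm$ equals $\Gamma$. Up to that time the path covers an interval $[a_\pm-\Gamma,a_\pm]$. Define

$$Y(\Gamma)=a_+(\Gamma)+a_-(\Gamma)-\Gamma.$$

For an integer $n\ge1$ put $T=\lceil n^{2.1}\rceil$. Call $n$ *good* if all of the following hold:

1. The first $T$ blocks on each side are embedded by time $2T$, and (23) holds.
2. Every $\Delta$ and $\Omega$ with indices in $[-T,T]$ is at most $T^{0.43}$.
3. Both times $t_\pm(n)$ are at most $T-2$.
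4. The sample is $\min(nD,1)$-regular.

The event that $n$ is bad belongs to $\mathcal F_{2T}$ and has probability at most $C_pn^{-p}$. Let $\Xi\ge1$ be the largest bad integer.

**Lemma 4.** For $\Gamma>\Xi$ and $L=\infty$,

$$\big|\tfrac12\ln g(De^{-\Gamma})+Y(\Gamma)\big|\le C\Gamma^{0.91}.\tag{24}$$

*Proof.* Take $n=\lceil\Gamma\rceil$ and $\omega=De^{-\Gamma}$. The symbol $\lesssim$ will hide factors $\exp(CT^{0.43})$. We cut off solutions of $M\psi=0$ or $M^T\phi=0$ by a linear ramp inside one block. The residual then has squared norm at most $CD$ times the largest squared amplitude in that block.

In (6), use the solution starting from $y$, cut off in a block where $B_+$ attains $a_+$. Its amplitude there is $\lesssim e^{-a_+}$, and its earlier amplitudes are $\lesssim e^{\Gamma-a_+}$. Hence $\|W_+\|\lesssim e^{\Gamma-2a_+}$. The same bound holds on the left, so $g\lesssim e^{-2Y}$.

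For the converse, let $v$ and $v'$ be the top right and left singular vectors of $\Pi_{T\ell,-T\ell}$. Put

$$y_j=e^{-F(-T,0)}\Pi_{j,-T\ell}v,\qquad l_j=e^{-F(0,T)}\Pi_{T\ell,j}^Tv'.$$

Then $\psi_j=e_1^Ty_{j+1}$ and $\phi_j=e_1^Tl_{j+1}/J^x_j$ solve the two homogeneous equations. Their restrictions to the left and right halves satisfy

$$|\langle\phi,K\psi\rangle|=l_0^Ty_0=e^{-\Delta(-T,0,T)}.$$

The bounds on $\Delta$ also give $|l_{i\ell}|\lesssim e^{B_+(i)}$ and $|y_{-i\ell}|\lesssim e^{B_-(i)}$. Cut off each solution where $B_\pm$ attains $a_\pm-\Gamma$. The two factors in the denominator of (8) are then $\lesssim De^{2a_\pm-2\Gamma}$. This gives $e^{-2Y}\lesssim g$. ∎

## V. Exact solution of the survival problem

By Proposition 3 and Lemma 4, the spin keeps a magnetization of order $D^{\beta_0}$ roughly when $Y$ stays positive. We now estimate the probability of this event, allowing for the errors in (24).

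### A. Solution of the master equation

Let $b_\pm(\Gamma)$ be the maximum of $B_\pm$ before it first falls by $\Gamma$ from its running maximum. Put

$$\zeta=b_++b_--\Gamma,\qquad\alpha=2\delta\ell/\sigma^2\asymp\delta/D.$$

Since $a_\pm\le b_\pm$, we have $Y\le\zeta$.

The excursions below the running maximum form a Poisson process. Per unit increase of the maximum, those deeper than $\Gamma$ occur at the rate $\nu=\alpha/(e^{\alpha\Gamma}-1)$ [15], which is $1/\Gamma$ when $\alpha=0$. Thus $b_\pm(\Gamma)$ is exponentially distributed with parameter $\nu$. As $\Gamma$ grows, it jumps at the rate $r=-\nu'/\nu=\nu+\alpha$. Each jump is an independent exponential variable with parameter $\nu$.

Fix $\kappa=0.96$. For $\Gamma_0\ge1$, let $\mathcal S_\pm(\Gamma_0)$ be the event

$$b_+(\Gamma)+b_-(\Gamma)\ge(\Gamma\pm\Gamma^\kappa)-(\Gamma_0\pm\Gamma_0^\kappa)\quad\text{for all }\Gamma\ge\Gamma_0.$$

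**Lemma 5.** $\mathbb P(\mathcal S_\pm(\Gamma_0))\asymp\min(1,\alpha\Gamma_0)^\beta$.

*Proof.* The barrier moves at the speed $v=1\pm\kappa\Gamma^{\kappa-1}\in(0,2)$. The density $p$ of surviving paths at distance $z>0$ from it solves

$$\partial_\Gamma p=v\,\partial_zp+2r\,(p*\nu e^{-\nu z}-p).$$

The solution is unique because the jump rate is bounded. We use Fisher's ansatz [1], $p=(p_1\nu+p_2\nu^2z)e^{-\nu z}$, which remains exact for a variable speed. Substitution gives

$$p_1'=-(r+v\nu)p_1+v\nu p_2,\qquad p_2'=rp_1-v\nu p_2,$$

with $(p_1,p_2)=(0,1)$ at $\Gamma_0$. For $\Gamma\le1/\alpha$, the coefficient matrix is

$$\frac1\Gamma\begin{pmatrix}-2&1\\1&-1\end{pmatrix}+O(\alpha+\Gamma^{\kappa-2}).$$

The constant matrix has the positive left eigenvector $(1,2-\beta)$, with eigenvalue $-\beta$. Both $p_1$ and $p_2$ stay nonnegative. Hence the logarithmic derivative of $p_1+(2-\beta)p_2$ is $-\beta/\Gamma$ plus an error with bounded integral.

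Beyond $1/\alpha$ we have $(p_1+p_2)'\ge-2\nu(p_1+p_2)$ and $\int\nu\,d\Gamma\le C$, so only a constant factor is lost. ∎

For $k\ge1$, let $\mathcal E_k$ be the event that $\zeta(\Gamma)\ge-k-\Gamma^\kappa$ for all $\Gamma>0$. It is contained in $\mathcal S_-(Ck)$. Restarting $B_\pm$ at time $t$ lowers $b_\pm$ by at most $\max_{[0,t]}|B_\pm|$. The Markov property and the Cauchy–Schwarz inequality therefore give

$$\mathbb P(\mathcal B\cap\mathcal E_k)\le C\,\mathbb P(\mathcal B)^{1/2}\big((k+t)\alpha\big)^\beta,\qquad\mathcal B\in\mathcal F_t,\ t\ge1.\tag{25}$$

### B. Survival with a margin

**Lemma 6.** There are a constant $\Gamma_1$ and an event $\mathcal G\subset\mathcal E_2$, with $\mathbb P(\mathcal G)\ge c\alpha^\beta$, on which $Y(\Gamma)\ge\frac12\Gamma^{\kappa^2}-2$ for all $\Gamma\ge\Gamma_1$.

*Proof.* Consider the event that $b_\pm(\Gamma/2)\ge\Gamma^\kappa$ for all $\Gamma\ge\Gamma_1$. Since $\nu\le1/\Gamma$, a union bound over dyadic scales shows that its probability exceeds $1/2$ for large $\Gamma_1$.

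Let $\mathcal G$ be its intersection with $\mathcal S_+(1)$. Both events are decreasing in the Poisson processes of excursions. The Harris inequality [16] and Lemma 5 give $\mathbb P(\mathcal G)\ge c\alpha^\beta$.

On $\mathcal G$ we have $\zeta(\Gamma')\ge\Gamma'^\kappa-2$ for all $\Gamma'$. For $\Gamma\ge\Gamma_1$ we also have

$$a_\pm(\Gamma)\ge\min\big(b_\pm(\Gamma/2),\Gamma/2\big)\ge\Gamma^\kappa.$$

Let $\bar a_\pm\in[0,a_\pm]$ be the maximum of $B_\pm$ before it first reaches $a_\pm-\Gamma$. At that time it has fallen by $\Gamma_\pm=\bar a_\pm+\Gamma-a_\pm$. Put $\Gamma'=\min(\Gamma_+,\Gamma_-)$. Then $b_\pm(\Gamma')\le\bar a_\pm$, and so

$$Y(\Gamma)\ge\zeta(\Gamma'),\qquad\Gamma'\ge\min(a_+,a_-)-Y(\Gamma).$$

Either $Y(\Gamma)\ge\Gamma^\kappa/2$ or $\Gamma'\ge\Gamma^\kappa/2$. The claim follows in both cases. ∎

## VI. Properties of the magnetization

### A. Phase boundary

Let $\delta>0$. Almost surely,

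$$Z=\delta\sum_{n\ge0}\big(\|\Pi_{n,0}\|^2+\|\Pi_{0,-n}\|^2\big)<\infty.$$

By (7), for every $L$,

$$\|W_\pm(\omega)\|\le C\min(Z\omega/\delta,\,1/\omega).\tag{26}$$

Equation (12), its mirror version and dominated convergence show that $\ln m_L$ is a Cauchy sequence. Thus $m$ exists and is positive.

By (21), (22) and a union bound, $\ln\|\Pi_{n,0}\|+\delta n-(Dn)^{2/3}$ has a supremum over $n$ that is tight uniformly in $\varepsilon$. The same holds on the left. Consequently $Z$ is uniformly tight whenever $D/\delta$ is bounded.

Let $\delta<0$. By (22) and the Borel–Cantelli lemma, $\ln\|\Pi_{k,j}\|=|\delta|(k-j)+o(L)$ almost surely, uniformly for $-L\le j\le k\le L$. In (8), use the two solutions generated by the top singular vectors of $\Pi_{L,-L}$, without cutoff, and take $\omega=e^{-|\delta|L}$. This gives $g\ge e^{2|\delta|L-o(L)}$, so $m_L\to0$ by (10).

The case $\delta=0$ is covered by the upper bound below.

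### B. Moments

*The range $\delta\ge D$.* Equations (15) and (17) give $\mathbb Em^q\le C\delta^{q\beta_0}$. With probability at least $1/2$, the sample is $C\delta$-regular and $Z\le C$. Equations (16) and (26) then give $m\ge c\delta^{\beta_0}$. This proves (4) in this range.

*Upper bound for $0\le\delta\le D$.* If $g_*=\infty$, then $m_L\to0$. Otherwise suppose that $\Xi=n$ and $e^{k-1}\le(1+g_*)^{1/2}<e^k$.

For $\Gamma>n$, Lemma 4 gives $\zeta\ge Y\ge-k-C\Gamma^{0.91}$. For $\Gamma\le n$ we have $\zeta\ge-n$. Hence $\mathcal E_{k+n+C}$ occurs. The integer $n$ is bad and $n+1$ is good, so (15) and (25) give

$$\mathbb E\limsup_Lm_L^q\le C_pD^{q\beta_0}\alpha^\beta\sum_{n,k\ge1}n^{q\beta_0-p/2}e^{-qk}(k+n^{2.1})^\beta.$$

The sum converges for large $p$. This is the upper bound in (4), and it shows that $m=0$ at $\delta=0$.

*Lower bound for $0<\delta\le D$.* By (25),

$$\mathbb P(\mathcal G,\ \Xi>n_0)\le C_p\alpha^\beta\sum_{n>n_0}n^{2.1\beta-p/2}.$$

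For a large constant $n_0\ge\Gamma_1$, this is at most $\frac12\mathbb P(\mathcal G)$. On the rest of $\mathcal G$, the sample is $u$-regular with $u=(n_0+1)D$. Since $\kappa^2>0.92$, Lemmas 4 and 6 give

$$g(De^{-\Gamma})\le C\exp(-\Gamma^{0.9})\qquad(\Gamma>n_0).$$

At higher frequencies $g\le C$ by Lemma 2. Equation (16) now shows that $m\ge cD^{\beta_0}$ with probability at least $c(\delta/D)^\beta$. This completes the proof of Theorem 1. ∎

### C. The limiting distribution

Take $U$ from (19) with $\bar\delta=1$, or from (20) with $\bar s=1+\rho x$. Define its Weyl function by the continuum form of (6):

$$\omega\,y^T\mathcal W(\omega)y=\lim_{\tau\to\infty}\ \min_{f(0)=y}\int_0^\tau\big(|Uf'|^2+\omega^2|Uf|^2\big)dt.$$

Let $\mathcal W_\pm$ be two independent copies. At $x=0$ they reduce to $\mathcal W_0=(\sqrt{1+\omega^2}-1)/\omega$ times the identity.

For a function $W$ of the form (5), build $\Lambda$ from its measure as in (9). Put $N=V(1+WV)^{-1}$, and define $N'$ from $V'$ in the same way. With $\omega_{n+1}=\omega_1$, set

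$$\mathcal D(W;V,V')=-\sum_{n\ge1}\frac1n\int\operatorname{tr}\Big[\prod_{i=1}^nN(\omega_i)\Lambda(\omega_i,\omega_{i+1})-\prod_{i=1}^nN'(\omega_i)\Lambda(\omega_i,\omega_{i+1})\Big]\prod_{i=1}^n\frac{d\omega_i}{\omega_i}.\tag{27}$$

The limit in Theorem 2 is

$$\mathcal R_x=\exp\big[\mathcal D(\mathcal W_-;\mathcal W_+,\mathcal W_0)+\mathcal D(\mathcal W_0;\mathcal W_-,\mathcal W_0)\big].\tag{28}$$

*Proof of Theorem 2.* Let $W^0_\pm$ belong to the clean chain with $s=\delta$. Expanding the logarithms in (10) and in its mirror version gives the exact identity

$$\ln\frac{m_L}{m^0_L(\delta)}=\mathcal D(W_-;W_+,W_+^0)+\mathcal D(W_+^0;W_-,W_-^0).\tag{29}$$

Set $\ell=\lceil1/\delta\rceil$. Let $L$ grow so quickly that $L/\ell\to\infty$ and the left side differs from $\ln(m/m_0(\delta))$ by $o(1)$ in probability.

The variable $Z$ is tight, and by (17) the sample is $u$-regular with $u/\delta$ tight. Along subsequences we may therefore use Skorokhod's representation theorem. It makes the paths of Section IV converge almost surely, while $Z$ and $u/\delta$ stay bounded. Below, $C'$ may depend on these bounds.

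*Convergence of the Weyl matrices.* On $[0,\tau\ell)$, the matrices in (7) are Riemann sums. Let $\mathbf a$ and $\mathbf b$ be the row $e_1^T$ and the column $e_1/J^x$ in the adapted basis. In case I keep only their first components.

In case I, (18) shows that $G/\ell$ tends, up to a sign, to $v_0^{-1}$ times the Volterra operator with kernel $U(t)U(t')^{-1}$. Here $v_0=1/(|\mathbf a||\mathbf b|)$.

In case A, the two indices of $G$ carry the rotating factors $\mathbf a(A^0)^{n+1}$ and $(A^0)^{-j-1}\mathbf b$. In each sum occurring in $\Phi^T(GG^T)^i\Phi$, their outer products average to $|\mathbf a|^2/2$ or $|\mathbf b|^2/2$ times the identity. The same Volterra operator results, with $v_0=2/(|\mathbf a||\mathbf b|)$.

Equation (14) allows us to let $\tau\to\infty$. We obtain

$$W_\pm(v_0\delta\omega)\to(|\mathbf a|/|\mathbf b|)^{\pm1}\mathcal W_\pm(\omega),$$

where in case I the limit is multiplied by $\operatorname{diag}(1,0)$. The clean matrices converge in the same way to $\mathcal W_0$. The prefactors cancel in (27), and $v_0\delta$ drops out because $d\omega/\omega$ is scale invariant.

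*Convergence of the series.* In rescaled frequencies, (13) and (26) give

$$\|W_\pm\|+\|W^0_\pm\|\le C',\qquad\|N-N'\|\le C'\min(\omega,\omega^{-1/6}).$$

The rescaled measures satisfy $\|\mu[0,E]\|\le C'E$. Convergence of their transforms (5) thus implies vague convergence with uniformly controlled tails. It follows that $\mathcal W_\pm$ have the form (5) and that $\Lambda$ converges pointwise. Summing (9) over dyadic ranges of $E$ gives

$$\|\Lambda(\omega,\omega')\|\le C'\min(\omega/\omega',\omega'/\omega)^{1/2}.$$

Telescope the difference of products in (27). The last two displays provide an integrable majorant for each $n$, so each integral converges.

By (11) and the trace-norm bound preceding (12), the $n$th integral is at most $C'n\,[Q/(1+Q)]^{n-1}$ in modulus, with $Q\le C'$. The series therefore converges uniformly, and (29) tends to the finite quantity $\ln\mathcal R_x$. The law of this limit does not depend on the subsequence.

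Theorem 1 bounds all moments of $m/m_0(\delta)$, so the moments converge as well. ∎

## VII. Conclusions

The order parameter of the random Dirac description exists as a random variable. After division by the clean magnetization, it retains no dependence on the microscopic disorder beyond $x$ and $\rho$. Its moments satisfy

$$\mathbb E\,\mathcal R_x^q\asymp(1+x)^{q\beta_0-\beta},\qquad\mathcal R_0=1.$$

For $\delta\gg D$ the magnetization is concentrated at its clean value. For $\delta\ll D$ its mean is carried by a fraction $\asymp(\delta/D)^\beta$ of the sites, each with a moment of order $D^{\beta_0}$. The amplitude of Fisher's law is therefore of order $D^{\beta_0-\beta}$.

The results also refine the conclusions of Ref. [2] about the anisotropy transition. Exchanging the $x$ and $y$ axes reverses $s$ and leaves $\lambda$ unchanged.

- If $\rho=0$, then $\lambda=0$ and the two ferromagnets still meet. The matrices $\mathcal W_\pm$ are scalar, so every trace in (27) doubles. Hence $\mathcal R_x$ has the law of the square of its Ising counterpart. The two transitions share $\beta$ but have different scaling functions.
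- If $\rho>0$, both magnetizations vanish for $|s|\le\lambda\simeq D_b$, in agreement with the fermionic criterion [3]. Each edge of this interval is a transition with Fisher's exponent.

We have assumed weak, bounded disorder and a nonzero mean field. We have not evaluated $\mathbb E\,\mathcal R_x$ in closed form, and we have not treated spin correlations at finite separation.
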